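\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz-cd}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label={\upshape(\roman*)}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{thmnonumber}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
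\newcommand{\bA}{\mathbf A}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\KH}{K\!H}
\newcommand{\KX}{K\!X}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\lf}{\mathrm{lf}}
\newcommand{\Ch}{\mathrm{Ch}^b}
\newcommand{\rprod}{{\textstyle\prod}'}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cofib}{cofib}

\title{The algebraic $K$-theory of finite propagation operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the coarse Baum--Connes conjecture holds before completion: for every space of bounded geometry, the algebraic $K$-theory of the locally compact operators of finite propagation is coarse $K$-homology. The same groups compute the homotopy $K$-theory of Roe's algebra of locally trace-class operators, and its algebraic $K$-theory in non-positive degrees. We also show that the first statement fails without bounded geometry.
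\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Coarse index theory on a proper metric space $M$ takes place in a chain of algebras
\[
\cB M\subset \cB^pM\subset \C[M]\subset C^*M .
\]
Here $\C[M]$ consists of the locally compact operators of finite propagation, and the Roe algebra $C^*M$ is its norm closure. The subalgebra $\cB^pM$ consists of the locally $p$-summable operators, and $\cB M=\cB^1M$. The first three are ideals in the algebra $\cA M$ of all bounded operators of finite propagation.

Roe \cite{Roe} constructed index classes in the algebraic $K$-theory of $\cB M$, where trace formulas pair them with coarse cohomology. The coarse Baum--Connes conjecture concerns the other end of the chain. Its assembly map starts from coarse $K$-homology and factors as
\begin{equation}\label{eq:factor}
\mu\colon \KX_*(M)\xrightarrow{\ \mu^{\alg}\ }K^{\alg}_*(\C[M])\longrightarrow K^{\tp}_*(C^*M),
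\end{equation}
see \S\ref{sec:mu}. Even for spaces of bounded geometry, $\mu$ need not be surjective \cite{HLS}, and by a recent preprint it need not be injective \cite{OAIa}. One would like to know which of the two arrows is responsible. In particular, is every algebraic class an index class?

Engel and Ludewig met this question in their work on Roe's conjecture that the trace pairing agrees with the index pairing on the Higson corona. They verify the conjecture on index classes, and reach the other classes through Weibel's homotopy $K$-theory $\KH$.

\begin{thmnonumber}[{\cite[Theorem B]{EL}}]
Let $M$ be a complete Riemannian manifold for which $K^{\lf}_*(M)\to K^{\tp}_*(C^*M)$ is onto and $\KH_*(\cB M)\to K_*^{\tp}(C^*M)$ is one-to-one. Then the two pairings agree on $K_0^{\alg}(\cB M)$ and $K_1^{\alg}(\cB M)$, for all classes coming from a Higson dominated corona that compactifies $M$ to a finite CW-pair.
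\end{thmnonumber}

They check the hypotheses for $\R^n$ using work of Bunke and Engel. They also state that they do not expect all of $K_*^{\alg}(\cB M)$ to consist of index classes, even for $M=\R^n$. Bunke \cite{Bun} has since studied the same comparison within coarse homotopy theory.

Our main result computes the groups in question. We say that $M$ has \emph{bounded geometry} if it has a coarsely dense subset $X$ which is uniformly locally finite, meaning that $\sup_{x\in X}|B(x,r)\cap X|<\infty$ for each $r$.

\begin{thmA}
Let $M$ be a proper metric space of bounded geometry and let $1\le p<\infty$.
\begin{enumerate}
\item The map $\mu^{\alg}\colon \KX_j(M)\to K_j^{\alg}(\C[M])$ is an isomorphism for every $j\in\Z$.
\item The natural maps $\KH_*(\cB^pM)\to \KH_*(\C[M])\leftarrow K_*^{\alg}(\C[M])$ are isomorphisms. Thus $\KH_*(\cB^pM)\cong \KX_*(M)$, and the comparison map to $K_*^{\tp}(C^*M)$ is the coarse assembly map $\mu$.
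\item The resulting map $K_j^{\alg}(\cB^pM)\to \KX_j(M)$ is an isomorphism for $j\le0$. If $M$ is connected and non-compact, so is the map $K_1^{\alg}(\cA M,\cB^pM)\to \KX_1(M)$ from the relative group.
\end{enumerate}
\end{thmA}

So, under bounded geometry, every failure of the coarse Baum--Connes conjecture is caused by the norm completion. The two hypotheses of Engel and Ludewig together imply that conjecture for $M$. What they use them for, however, is true in general: each class in $\KH_*(\cB M)$ is the index of a $K$-homology class of a Rips complex. In degree zero their expectation turns out to be too pessimistic. For example, $K_0^{\alg}(\cB\R^n)$ vanishes for odd $n$, and for even $n$ it is infinite cyclic, generated by the index of the Dirac operator.

We deduce Theorem A from an algebraic statement which allows arbitrary coefficients and growth conditions. A \emph{translation ring} on $X$ is a ring of finite propagation $X\times X$-matrices, over any unital ring, that contains all $0$--$1$ matrices of finite propagation. In \S\ref{sec:trans} we attach to it a simplicial additive category $\bA_\bullet$ of block diagonal matrices.

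\begin{thmB}
For every translation ring $A$ on a uniformly locally finite metric space, the canonical map $|K(\bA_\bullet)|\to K(A)$ of non-connective $K$-theory spectra is an equivalence.
\end{thmB}

As a second application, $K_0$ of the uncompleted uniform Roe algebra is the uniformly finite homology group $H_0^{\mathrm{uf}}(X;\Z)$; see Corollary~\ref{cor:uf}. Our last result shows that the hypothesis on $M$ in Theorem A is needed.

\begin{thmC}
Let $M$ be the coarse disjoint union of the groups $(\Z/n)^n$, for $n$ even, with their standard word metrics. Then the cokernel of $\mu^{\alg}\colon \KX_0(M)\to K_0^{\alg}(\C[M])$ has an element of infinite order.
\end{thmC}

The closest earlier results are the following. Coarse assembly in algebraic $K$-theory, without norm conditions, was treated under finite asymptotic dimension by Bartels \cite{Bar} and under finite decomposition complexity by Ramras--Tessera--Yu \cite{RTY}. For group rings, Yu \cite{Yu} proved rational injectivity of assembly with Schatten class coefficients. Corti\~nas--Tartaglia \cite{CTa} derived an isomorphism with compact operator coefficients from the Baum--Connes conjecture for a-T-menable groups. The recent proof of the Bass conjecture \cite{OAIb} is another instance of an uncompleted algebra behaving better than its $C^*$-completion.

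\subsubsection*{Outline of the argument.}

We tensor a module at $x\in X$ with the chain complex of the contractible space of all long paths of bounded speed that start near $x$. A change of starting point only delays such a path. After this transfer, morphisms therefore move essentially in a single direction, that of the time shift.

We then construct three functions on the path space which vary slowly in time, and such that a path stays in a ball of fixed radius as long as one of them stays positive. This is the main step, and it uses random weights on $X$. A Mayer--Vietoris argument reduces the problem to the three regions where the functions are positive. There, averaging over long times gives arbitrarily good control while the dimension stays fixed.

The transfer is modelled on those of Farrell--Jones and Bartels--L\"uck \cite{BL}, and the use of reduced products follows \cite{BKW}. The random weights are the exponential shifts of \cite{MPVX}, combined with the Lov\'asz local lemma and Maurey's sampling argument. The three functions play the role of markers in mean dimension theory \cite{Lin}. Section~\ref{sec:main} proves Theorem B, and Section~\ref{sec:assembly} proves Theorems A and C.

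\section{Preliminaries}

We write $K$ for the non-connective algebraic $K$-theory spectrum of rings, additive categories and dg categories. It is Morita invariant, preserves filtered colimits and takes Verdier sequences to fibre sequences \cite{BGT}. For an ideal $I\subset A$, let $K(A,I)$ be the fibre of $K(A)\to K(A/I)$. Its homotopy groups in degrees $\le0$ depend only on $I$. Homotopy $K$-theory $\KH(A)=|K(A[\Delta^\bullet])|$ has this excision property in all degrees \cite{Wei}.

\subsection{The algebraic assembly map}\label{sec:mu}

The following observation also appears in \cite{CP}.

\begin{lem}\label{lem:stable}
Let $C$ be a $C^*$-algebra whose multiplier algebra contains isometries $s_1,s_2,\dots$ with orthogonal ranges. Then $K_*^{\alg}(C)\cong \KH_*(C)\cong K_*^{\tp}(C)$ via the natural maps.
\end{lem}

\begin{proof}
The conclusion holds for the stable algebra $C\otimes\KK$ \cite{SW,Ros}. Compose the corner embedding $C\to C\otimes\KK$ with $c\otimes e_{ij}\mapsto s_ics_j^*$. The result is conjugation by $s_1$, which induces the identity in all three theories. So the maps for $C$ are retracts of those for $C\otimes\KK$.
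\end{proof}

Let $Z$ be a separable proper metric space, where infinite distances are allowed. Let $\mathbf F(Z)$ be the category of non-degenerate representations of $C_0(Z)$ on separable Hilbert spaces and bounded operators of finite propagation. Let $\mathbf C(Z)$ be its ideal of locally compact operators, and let $\mathbf Q(Z)\subset\mathbf F(Z)/\mathbf C(Z)$ be the image of the pseudolocal operators. These categories are functorial for proper continuous coarse maps.

Every pseudolocal operator has finite propagation modulo locally compact ones, so $\mathbf Q(Z)$ is the Paschke category of $Z$. In both $\mathbf F(Z)$ and $\mathbf Q(Z)$, every object is a summand of a fixed ample one; see \cite[Chapters 5, 6 and 12]{HR} for these facts. Lemma~\ref{lem:stable} applies to the endomorphism algebra of an ample object of $\mathbf Q(Z)$. By Paschke duality, the source of the boundary map
\[
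\mu^{\alg}_Z\colon K^{\lf}(Z):=\Omega K(\mathbf Q(Z))\longrightarrow K(\mathbf F(Z),\mathbf C(Z))=:K^{\mathrm{fp}}(Z)
\]
is therefore analytic $K$-homology. The map is natural in $Z$, and its composite with the map to $K_*^{\tp}(C^*Z)$ is the usual assembly map. In degree zero it is the boundary construction of \cite[\S4.1]{EL}.

Choose a locally finite, coarsely dense subset $X\subset M$. Let $N^R$ be the simplicial complex whose simplices are the subsets of the balls $B(x,R)$ of $X$. These complexes are cofinal with the Rips complexes, so $\KX_*(M)=\colim_RK_*^{\lf}(N^R)$. Each of them is coarsely equivalent to $M$, and the colimit of the maps $\mu^{\alg}_{N^R}$ is a map
\[
\mu^{\alg}\colon \KX_*(M)\longrightarrow\pi_*K(\cA M,\C[M]).
\]

The target is $K_*^{\alg}(\C[M])$ in degrees $\le0$. If $X$ is uniformly locally finite, this holds in all degrees, for the following reason. We may let the algebras act on $\ell^2(X,H)$, with $H=\ell^2(\N)$. An element of $\C[M]$ is a finite sum of products $vt$, with $v$ a $0$--$1$ matrix and $t$ in the diagonal $C^*$-algebra $\ell^\infty(X,\KK)$. Finitely many elements of a $C^*$-algebra have a common right factor $c^2$ with $c\ge0$. So the same is true in $\C[M]$, and $c$ and $c^2$ have the same left annihilator. This is the triple factorization property, which implies excision \cite[Theorem C]{SW}. We have now defined \eqref{eq:factor}.

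\subsection{Translation rings}\label{sec:trans}

Until the end of Section~\ref{sec:main}, $X$ is uniformly locally finite and $A$ is a translation ring on $X$. For each $r$, we can colour $X$ with finitely many colours so that distinct points of the same colour are more than $r$ apart.

The ring $A$ contains all integer matrices with bounded entries and finite propagation. It is also closed under replacing an arbitrary set of entries by zero. Indeed, the diagonal projections onto the colours cut a given matrix into finitely many pieces with at most one non-zero entry in each column, and further diagonal projections delete columns.

\begin{defn}
A \emph{module} is a set $\Sigma$ with a \emph{position} map $\Sigma\to X$, $\sigma\mapsto|\sigma|$, whose fibres have uniformly bounded finite size. It is a finite disjoint union of sets which inject into $X$. A morphism $\Sigma\to\Sigma'$ is a $\Sigma'\times\Sigma$-matrix whose blocks with respect to such decompositions lie in $A$.

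For $q\ge-1$, an object of $\bA_q$ is a module with $q+1$ further maps $\Sigma\to X$, called \emph{labels}, each at bounded distance from the position map. Morphisms in $\bA_q$ may have non-zero entries only between elements with the same labels.
\end{defn}

Deleting and repeating labels makes $\bA_\bullet$ an augmented simplicial additive category, and $\bA_{-1}$ is Morita equivalent to $A$. For any augmented simplicial additive or dg category $\cV$, put
\[
\Phi(\cV)=\cofib\big(|K(\cV_\bullet)|\longrightarrow K(\cV_{-1})\big).
\]
Theorem B asserts that $\Phi(\bA)\simeq0$. Note that $\Phi(\bA)\simeq\Phi(\Ch\bA)$, where $\Ch$ denotes the dg category of bounded complexes.

For a finite set $B$, let $\bA^B$ be the variant of $\bA$ whose objects carry additional labels indexed by $B$. Morphisms must preserve them, and the simplicial operators leave them alone. Copying one of them is an extra degeneracy. Hence
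\begin{equation}\label{eq:extra}
\Phi(\bA^B)\simeq0\qquad\text{if }B\ne\emptyset .
\end{equation}

\subsection{Controlled complexes}

Let $Z$ be a graph, with its path metric and with a map $z\mapsto|z|$ from its vertices to $X$. A \emph{complex over $Z$} is a bounded complex in $\bA_q$ in which each basis element $\sigma$ has a \emph{location} $\lambda(\sigma)\in Z$, such that the distance between $|\sigma|$ and $|\lambda(\sigma)|$ is bounded. It has \emph{size} at most $r$ if $d_Z(\lambda(\sigma_0),\lambda(\sigma_l))\le r$ for every sequence $\sigma_0,\dots,\sigma_l$ in which each element occurs in the boundary of the preceding one. The $Z$-propagation of a graded map is measured using locations.

Let $\bZ=(Z_i)$ be a family of such graphs, indexed by $\N$ or by $\N^2$. ``For almost all $i$'' will mean ``whenever the first coordinate of $i$ is large enough''.

\begin{defn}
An object of the dg category $\cV(\bZ)_q$ is a family of complexes $C_i$ over $Z_i$, given for almost all $i$, of uniformly bounded size. Morphisms are families of graded maps of uniformly bounded $Z_i$-propagation. Families that agree for almost all $i$ are identified.
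\end{defn}

No other bound has to be uniform in $i$. These categories are closed under shifts and mapping cones. For a sequence of spectra or categories, write $\rprod_mE_m=\colim_k\prod_{m\ge k}E_m$. There is a natural map $\Phi(\rprod_m\cV_m)\to\rprod_m\Phi(\cV_m)$.

Call a collection $\cU$ of families of subsets $U=(U_i\subset Z_i)$ an \emph{ideal} if it is closed under subsets, finite unions and uniform thickenings. Let $\cV_{\cU}\subset\cV(\bZ)$ be the full subcategory of objects located in a member of $\cU$. A single family $U$ generates an ideal, and we call the corresponding objects \emph{near $U$}.

\begin{lem}\label{lem:MV}
Let $\cU$ be generated by ideals $\cU_1,\dots,\cU_s$, and put $\cU_J=\bigcap_{j\in J}\cU_j$. Then
\[
\colim_{\emptyset\ne J\subset\{1,\dots,s\}}\Phi(\cV_{\cU_J})\simeq\Phi(\cV_{\cU}).
\]
\end{lem}

\begin{proof}
Ideals form a distributive lattice, so by induction we may take $s=2$. Let $C$ be located in $U_1\cup U_2$, with $U_j\in\cU_j$. Consider the smallest subcomplex that is spanned by basis elements and contains those located in $U_1$. By the size bound it lies in $\cV_{\cU_1}$, and the quotient lies in $\cV_{\cU_2}$. Hence
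\[
\cV_{\cU_1}/\cV_{\cU_1\cap\,\cU_2}\longrightarrow\cV_{\cU}/\cV_{\cU_2}
\]
is essentially surjective. A chain map from an object of $\cV_{\cU_1}$ to an object of $\cV_{\cU_2}$ factors through the smallest based subcomplex containing its image, and this lies in $\cV_{\cU_1\cap\,\cU_2}$. By Verdier's criterion the functor is also fully faithful. Now apply $K$ in each simplicial degree.
\end{proof}

\section{Main argument}\label{sec:main}

\subsection{Sparse markers}

In this subsection and the next, $\Gamma$ is a connected graph whose balls of radius one have at most $D$ vertices, where $D\ge2$. No constant will depend on $\Gamma$ except through $D$.

A \emph{path} is a right-continuous step function $\gamma$ from $\R$ to the finitely supported probability measures on $\Gamma$, subject to the speed limit
\[
d(x,x')\le1\quad\text{for }x\in\supp\gamma(t),\ x'\in\supp\gamma(t'),\ |t-t'|\le1 .
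\]
Given a positive integer $T$, its \emph{profile} is the family of $1$-Lipschitz functions
\[
a_z(t)=\frac1T\int_t^{t+T}\sum_x\gamma(s)(x)\,d(x,z)\,ds,\qquad z\in\Gamma .
\]
An \emph{observable} assigns to each path $\gamma$ a function $f=f^\gamma$ of $t$, compatibly with time translations, in such a way that
\begin{equation}\label{eq:obs}
|f^\gamma(t)-f^{\gamma'}(t)|\le C\sup_{z\in\Gamma,\ |s-t|\le C}|a^\gamma_z(s)-a^{\gamma'}_z(s)|
\end{equation}
for a constant $C$. For a family of observables we require a common constant. Sums, bounded products and Lipschitz functions of observables are observables. So are suprema over families, and suprema and integrals over time windows of bounded length.

\begin{prop}\label{prop:markers}
For every rational $\varepsilon\in(0,1)$ there are integers $T\ge5$ and $\rho_0$, and a family of observables $(u_z)_{z\in\Gamma}$ with values in $[0,1]$, such that for every path and every $t$:
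\begin{enumerate}
\item each $u_z$ is $1/T$-Lipschitz;
\item if $u_z(t)>0$, then $\supp\gamma(t)\subset B(z,\rho_0)$;
\item at most $\varepsilon T$ of the numbers $u_z(t)$ are non-zero;
\item $u_z(t')=1$ for some $z$ and some $t'$ with $|t-t'|\le\rho_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\beta=31\log D$ and choose $\delta\in(0,1)$ with $(3\beta\delta)^\varepsilon\le D^{-27}$. Then choose $T\ge5$ with $\varepsilon T\in\Z$ and
\begin{equation}\label{eq:T}
(1-e^{-5\beta})^T\le D^{-27},\qquad T\delta\ge4,\qquad 2T^2(2T+1)e^{-T\delta^2/2}<1 .
\end{equation}
For weights $\omega\colon\Gamma\to[0,T]$, define the \emph{score} of $z$ along $\gamma$ to be $\omega_z-\min_{[0,2T]}a_z$. Let $N_c(\gamma)$ be the set of vertices whose score is strictly greater than the maximal score minus $c$.

A \emph{walk} is a sequence $w=(x_0,\dots,x_{3T-1})$ with $d(x_i,x_{i+1})\le2$. We regard it as the step function with value $x_i$ on $[i,i+1)$, and define scores and $N_c(w)$ in the same way.

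\smallskip\noindent\emph{Step 1. There are weights such that every walk satisfies}
\begin{equation}\label{eq:walk}
|N_5(w)|\le T^2\qquad\text{and}\qquad|N_{3\delta}(w)|\le\varepsilon T .
\end{equation}
The vertex $x_0$ has score at least $-2T$, and any $z$ has score at most $7T-d(x_0,z)$. So $N_5(w)\subset B(x_0,10T)$, and \eqref{eq:walk} is a closed condition on the weights in this ball.

Let $E_z$ be independent exponential random variables of rate $\beta$. Given finitely many constants $b_z$, the probability that more than $k$ of the numbers $E_z-b_z$ lie within $c$ of their maximum is at most $(1-e^{-\beta c})^k$; compare \cite{MPVX}. To see this, condition on the $(k+1)$-st largest value and on the indices of the $k$ larger ones. By lack of memory, these $k$ numbers exceed that value by more than $c$ independently, each with probability at least $e^{-\beta c}$.

Call a vertex $x$ bad if $E_z>T$ for some $z\in B(x,10T)$, or if some walk starting at $x$ violates \eqref{eq:walk} when the scores are formed with $E$ and compared within this ball. At most $D^{6T}$ walks start at $x$. So $x$ is bad with probability at most
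\[
D^{10T}e^{-\beta T}+D^{6T}\big((1-e^{-5\beta})^{T^2}+(3\beta\delta)^{\varepsilon T}\big)\le3D^{-21T}.
\]
This event shares variables with fewer than $D^{20T}$ others, and $3eD^{-T}\le1$. By the local lemma \cite[Corollary 5.1.2]{AS}, any given finite set of vertices contains no bad vertex with positive probability. In that case $\omega=\min(E,T)$ satisfies \eqref{eq:walk} for all walks starting in the set. Compactness of $[0,T]^\Gamma$ gives weights that work for all walks. We fix such weights.

\smallskip\noindent\emph{Step 2. Every path satisfies $|N_\delta(\gamma)|\le\varepsilon T$.}
Draw the $x_i$ independently from the measures $\int_i^{i+1}\gamma(s)\,ds$. This gives a random walk $w$. The integrands defining $a^w_z$ and $a_z^\gamma$ differ by at most $1$, and hence so do the scores. It follows that $N_3(\gamma)$ contains every vertex of maximal score along $w$. It also follows that $N_3(\gamma)\subset N_5(w)$, so $|N_3(\gamma)|\le T^2$.

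For an integer $s\in[0,2T]$, the difference $a_z^w(s)-a_z^\gamma(s)$ is the mean of $T$ independent centred variables, each ranging in an interval of length one. By Hoeffding's inequality, its absolute value exceeds $\delta/2$ with probability at most $2e^{-T\delta^2/2}$. The difference is also $2/T$-Lipschitz in $s$. By \eqref{eq:T}, there is an outcome $w$ for which the two scores differ by at most $\delta$ on all of $N_3(\gamma)$. For this outcome $N_\delta(\gamma)\subset N_{3\delta}(w)$, and \eqref{eq:walk} applies.

\smallskip\noindent\emph{Step 3. The observables.}
Put
\[
g(t)=\max_z\big(\omega_z-a_z(t)\big)\in[-T,T],\qquad \bar g(t)=\max_{|s-t|\le2T}g(s).
\]
Let $\chi$ be $1$ on $(-\infty,\delta/2]$, zero on $[\delta,\infty)$ and linear in between. Define
\[
u_z(t)=\max_{|s-t|\le T}\Big(\chi\big(\bar g(s)-\omega_z+a_z(s)\big)-\frac{|s-t|}T\Big).
\]
The maximum is unchanged if $s$ ranges over all of $\R$, which gives (i).

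If $u_z(t)>0$, then $\omega_z-a_z(s)>\bar g(s)-\delta$ for some $s$ with $|s-t|<T$. Hence $a_z(s)<2T+1$, and (ii) holds with radius $4T+1$. For (iii) we may assume $t=T$. Then $\bar g(s)\ge\max_{[0,2T]}g$, which is the maximal score. So $z\in N_\delta(\gamma)$, and Step 2 applies.

For (iv), start at $t$. As long as $\bar g-g>\delta/2$ at the current time, move by at most $2T$ so as to increase $g$ by more than $\delta/2$. This stops after at most $4T/\delta$ moves, at a time $t'$. A vertex $z$ realizing $g(t')$ has $u_z(t')=1$. Thus any $\rho_0\ge8T^2/\delta$ will do.
\end{proof}

\subsection{Three slow functions}

By (i) and (iii), new markers appear at an average rate of order $\varepsilon$. We turn the times at which they appear and disappear into slowly varying functions.

\begin{prop}\label{prop:slow}
For every rational $\kappa\in(0,1/8]$ there are $T\ge5$ and $\rho$ with the following property. For every $L\ge4$ there are observables $\theta_1,\theta_2,\theta_3$ with values in $[0,1]$ such that, for every path,
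\begin{enumerate}
\item each $\theta_j$ is $\kappa$-Lipschitz, and $\max_j\theta_j\ge1/2$;
\item if some $\theta_j$ is positive on an interval $I$ of length at most $L$, then $\bigcup_{t\in I}\supp\gamma(t)$ has diameter at most $\rho$.
\end{enumerate}
\end{prop}

It is essential that $\rho$ does not depend on $L$.

\begin{proof}
Apply Proposition~\ref{prop:markers} with $\varepsilon=\kappa/100$. With $J$ ranging over the closed intervals of length $L$ that contain $t$, put
\[
v_z(t)=u_z(t)-\max_J\min_Ju_z .
\]
Then $0\le v_z\le u_z$, and $v_z$ is $2/T$-Lipschitz. It has a zero in each closed interval of length $L$, namely where $u_z$ is smallest. It agrees with $u_z$ between any two zeros of $u_z$ that are at most $L$ apart.

Define entry and exit times by
\[
\tau_z^-(s)=s-\int_0^\infty\min_{[s-r,s]}\min(1,2v_z)\,dr,\qquad
\tau_z^+(s)=s+\int_0^\infty\min_{[s,s+r]}\min(1,2v_z)\,dr .
\]
The integrands vanish for $r\ge L$. Both functions are constant on every interval where $v_z\ge1/2$. If $v_z(s)>0$, then $v_z>0$ on $(\tau_z^-(s),\tau_z^+(s))$. Now put
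\[
\psi^\pm(t)=\sup_{z,s}\ \min\big\{(4v_z(s)-3)_+,\ (1-\kappa|\tau_z^\pm(s)-t|)_+\big\}.
\]
Only times with $|s-t|\le L+1/\kappa$ contribute, so $\psi^\pm$ are observables. They are $\kappa$-Lipschitz. The functions
\[
\theta_1=1-\psi^-,\qquad\theta_2=1-\psi^+,\qquad\theta_3=\min(\psi^-,\psi^+)
\]
satisfy (i).

Choose an integer $k\ge\max(2\rho_0,T,4/\kappa)$ and put $\rho=3(k+2)$. Suppose that the diameter in (ii) exceeds $\rho$. We show that every $\theta_j$ has a zero in $I$. The distance from a fixed vertex to $\supp\gamma(t)$ changes in steps of at most one. So there are times $t_0<t_1<t_2<t_3$ in $I$ at which consecutive supports are more than $k$ apart. Then $t_{i+1}-t_i\ge k$, and each $u_z$ vanishes at $t_i$ or at $t_{i+1}$.

By Proposition~\ref{prop:markers}(iv), we have $u_z(s)=1$ for some $z$ and some $s\in[t_1,t_2]$. This $u_z$ has zeros in $[t_0,t_1]$ and in $[t_2,t_3]$. Hence $v_z(s)=1$ and $\tau^\pm_z(s)\in I$. Since $\psi^\pm(\tau_z^\pm(s))=1$, both $\theta_1$ and $\theta_2$ have a zero in $I$.

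Suppose that $\theta_3>0$ on $I$. Let $E^\pm$ be the set of values $\tau_z^\pm(s)$ with $s\in[t_0,t_2]$ and $v_z(s)>3/4$. Moving such an $s$ by at most $T/8$ keeps $v_z\ge1/2$, and so does not change the value. We may therefore take $s$ in a grid of spacing $T/8$, and Proposition~\ref{prop:markers}(iii) gives
\[
|E^\pm|\le\varepsilon T\big(8(t_2-t_0)/T+1\big)\le9\varepsilon(t_2-t_0).
\]
Let $t\in[t_0+1/\kappa,t_1-1/\kappa]$. As $\psi^-(t)>0$, there are $z$ and $s$ with $v_z(s)>3/4$ and $|\tau_z^-(s)-t|<1/\kappa$. In particular $t_0<\tau_z^-(s)<t_1$. Since $v_z$ cannot be positive at both $t_1$ and $t_2$, we get $t_0<s<t_2$. Thus the $1/\kappa$-neighbourhood of $E^-$ covers an interval of length at least $(t_1-t_0)/2$, and
\[
t_1-t_0\le\frac4\kappa|E^-|\le\frac{36\varepsilon}\kappa(t_2-t_0).
\]
Reversing time, positivity of $\psi^+$ on $[t_1,t_2]$ gives the same bound for $t_2-t_1$. Adding the two bounds yields $1\le72\varepsilon/\kappa$, which is false.
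\end{proof}

Next we average over the time intervals on which $\theta_j$ is positive. Put
\[
G_j(t,s)=\min_{[t,s]}\min(1,8\theta_j),\qquad W_j(t,s)=(1-2|s-t|/L)_+\,G_j(t,s),
\]
where $[t,s]$ is the interval between $t$ and $s$. For $x\in\Gamma$, and whenever $\theta_j(t)\ge1/4$, define
\[
\nu_{j,x}(t)=\frac{\int W_j(t,s)\min\{1,(T+1-a_x(s))_+\}\,ds}{\int W_j(t,s)\,ds}\in[0,1].
\]

\begin{lem}\label{lem:average}
On their domains, the $\nu_{j,x}$ satisfy \eqref{eq:obs} with a common constant. Moreover:
\begin{enumerate}
\item $\sum_x\nu_{j,x}(t)\ge1$;
\item if $\nu_{j,x}(t)>0$, then $d(x,\supp\gamma(t))\le\rho+2T+1$;
\item $|\nu_{j,x}(t)-\nu_{j,x}(t')|\le24/L$ if $|t-t'|\le1$ and both are defined.
\end{enumerate}
\end{lem}

\begin{proof}
Numerator and denominator are observables. Since $\theta_j\ge1/8$ on $[t-1,t+1]$, the denominator is at least $1$. This gives \eqref{eq:obs}.

The function being averaged equals $1$ if $x\in\supp\gamma(s)$, and it vanishes if $x$ is more than $2T+1$ away from $\supp\gamma(s)$. This gives (i), and together with Proposition~\ref{prop:slow}(ii) it gives (ii).

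For (iii), note that $G_j(t,\cdot)=G_j(t',\cdot)$. Call this function $G$. It is non-increasing in $|s-t|$ on either side of $t$, so
\[
\|W_j(t,\cdot)-W_j(t',\cdot)\|_1\le\frac2L\int_{|s-t|\le3L/4}G\le\frac6L\int_{|s-t|\le L/4}G\le\frac{12}L\|W_j(t,\cdot)\|_1 .
\]
Normalizing the weights at most doubles the relative error.
\end{proof}

\subsection{The path complexes}\label{sec:paths}

We return to $X$. For $n\ge1$, let $\Gamma_n$ be the graph on $X$ that joins points at distance at most $2n$. It has bounded degree. For $m\ge1$, apply the previous subsection to each component of $\Gamma_n$, with
\[
\kappa=\frac1{8n},\qquad L=24m .
\]
Let $C$ be a constant for which all $\theta_j$ and $\nu_{j,x}$ satisfy \eqref{eq:obs}, and put $\eta=1/(Cnm)$. Choose integers $h\ge2/\eta$ and $\ell\ge2h(C+T+3)$.

Let $\cP=\cP_{n,m}$ be the space of words $y=(y_0,\dots,y_\ell)$ of finitely supported probability measures on $X$ such that the supports of any $h+1$ consecutive letters together have diameter at most $2n$. It is a locally finite polyhedral complex whose cells are products of simplices, and only finitely many shapes of cells occur. We subdivide it barycentrically until corresponding letters of two words in a common simplex are $\eta$-close in the $\ell^1$-norm.

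A word defines the path $\gamma(t)=y_{\lfloor ht\rfloor}$ in a component of $\Gamma_n$, extended by constants at both ends. Evaluation at the middle time $t_*=\ell/(2h)$ turns the $\theta_j$ and $\nu_{j,x}$ into functions of the word. We set $\nu_{j,x}=0$ for $x$ in the other components.

Define the graph $Z_{n,m}$ as follows. Its vertices are all points of $\cP_{n,m}$, and $|y|$ is a chosen point of $\supp y_0$. Two words are adjacent if
\begin{equation}\label{eq:edges}
|\theta_j(y)-\theta_j(y')|\le\frac1n\qquad\text{and}\qquad|\nu_{j,x}(y)-\nu_{j,x}(y')|\le\frac1m
\end{equation}
for all $j$ and $x$, the second condition being imposed when both terms are defined. Our choices give two kinds of edges. Two words are adjacent if, on the window $[t_*-C,t_*+C]$,
\begin{enumerate}[label={\upshape(\alph*)}]
\item their profiles differ by at most $\eta$, or
\item the profile of one is a translate of the profile of the other by a time of at most $1$.
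\end{enumerate}
By (a), any two points of a simplex of $\cP$ are adjacent. Put $\bZ=(Z_{n,m})_{n,m}$.

\begin{prop}\label{prop:null}
The map $\Phi(\cV(\bZ))\to\rprod_n\rprod_m\Phi(\bA)$ induced by forgetting locations is null-homotopic.
\end{prop}

\begin{proof}
For a non-empty $J\subset\{1,2,3\}$, let $\cV_J\subset\cV(\bZ)$ consist of the objects that are near $\{\theta_j\ge1/2\}$ for each $j\in J$. By Lemma~\ref{lem:MV}, $\Phi(\cV(\bZ))\simeq\colim_J\Phi(\cV_J)$.

For fixed $n$, let $\bZ^n_J$ be the family, indexed by $m$, of the subgraphs of $Z_{n,m}$ induced on $\bigcap_{j\in J}\{\theta_j\ge1/4\}$. By \eqref{eq:edges}, any fixed thickening of the locations of an object of $\cV_J$ lies in this subgraph once $n$ is large. Hence the bounds on size and propagation persist in the path metric of the subgraph. We obtain functors $\cV_J\to\rprod_n\cV(\bZ^n_J)$, natural in $J$. Reduced products of spectra commute with finite colimits. So it suffices to show, for each fixed $n$, that
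\begin{equation}\label{eq:inner}
\colim_J\Phi(\cV(\bZ^n_J))\longrightarrow\rprod_m\Phi(\bA)
\end{equation}
is null-homotopic.

By Lemma~\ref{lem:average}(ii), the sets $\{x:\nu_{j,x}(y)>0\}$ have diameter bounded independently of $m$. Colour $X$ with $N$ colours, independently of $m$, so that each such set contains each colour at most once. For a colour $c$, let $U_{j,c}$ be the set of words with $\nu_{j,x}\ge1/N$ for some $x$ of colour $c$. By Lemma~\ref{lem:average}(i), these $N$ sets cover $\{\theta_j\ge1/4\}$.

Let $B\subset\{1,2,3\}\times\{1,\dots,N\}$ be non-empty, with projection $J(B)$ to the first factor. Let $\cW_B\subset\cV(\bZ^n_{J(B)})$ consist of the objects that are near $U_{j,c}\cap\bZ^n_{J(B)}$ for all $(j,c)\in B$. An inclusion $B'\subset B$ gives a functor $\cW_B\to\cW_{B'}$. Applying Lemma~\ref{lem:MV} once for each $j\in J$ gives
\[
\colim_{J(B)=J}\Phi(\cW_B)\simeq\Phi(\cV(\bZ^n_J)).
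\]
The sets $B$ with $J(B)=J$ are cofinal among those with $J(B)\supset J$, because restricting $B$ to $J$ is a reflection. Hence the source of \eqref{eq:inner} is $\colim_B\Phi(\cW_B)$.

Consider an object of $\cW_B$ and a pair $(j,c)\in B$. For large $m$, every word in a fixed thickening of its locations determines a unique $x$ of colour $c$ with $\nu_{j,x}\ge1/(2N)$. If $m>2N$, adjacent words determine the same $x$, by \eqref{eq:edges}. For each $m$, the distance from $x$ to $|y|$ is bounded. So $x$ is an additional label, and differentials and morphisms preserve it for large $m$.

This defines functors $\cW_B\to\rprod_m\Ch\bA^B$, natural in $B$, which lift the forgetful functor. Thus \eqref{eq:inner} factors through $\colim_B\rprod_m\Phi(\bA^B)$, and this spectrum is zero by \eqref{eq:extra}.
\end{proof}

\subsection{The transfer}

For $F\subset X$ of diameter at most $2n$, let $\cP(F)\subset\cP$ be the finite subcomplex of words with $\supp y_0\subset F$.

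\begin{lem}\label{lem:homotopy}
Let $x\in F$. The complex $\cP(\{x\})$ is contractible. The identity of the pair $(\cP(F),\cP(\{x\}))$ is homotopic to a map into $\cP(\{x\})$, by a homotopy of pairs that moves each word within its ball of radius $2$ in $Z_{n,m}$.
\end{lem}

\begin{proof}
To contract $\cP(\{x\})$, move the last letter linearly to $y_{\ell-1}$, then the last two letters to $y_{\ell-2}$, and so on. This respects the condition on supports.

Let $Sy=(y_0,y_0,y_1,\dots,y_{\ell-1})$ be the delayed word. We join $y$ to $Sy$ through the words
\[
(y_0,\dots,y_{i-1},\ y',\ y_i,\dots,y_{\ell-1}),\qquad i=\ell,\ell-1,\dots,1,
\]
where $y'$ moves linearly from $y_i$ to $y_{i-1}$. Any $h+1$ consecutive letters of such a word are supported on at most $h+1$ consecutive letters of $y$, so the word lies in $\cP(F)$.

Repeating this $h$ times joins $y$ to $S^hy$, whose first $h+1$ letters all equal $y_0$. Finally we move the first letter linearly to the point mass at $x$. This is allowed because $F$ has diameter at most $2n$. The whole homotopy preserves $\cP(\{x\})$.

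For $s\le h$, the word $S^sy$ is adjacent to $y$ by (b). Inserting a letter changes each measure $\int_t^{t+T}\gamma$ by moving a mass of at most $1/h$ over a distance of at most $T+2$. So it changes the profile by at most $2/h\le\eta$. Changing the first letter does not affect the window at all. By (a), every word on the track is adjacent to some $S^sy$.
\end{proof}

\begin{prop}\label{prop:transfer}
There is a map $\Phi(\bA)\to\Phi(\cV(\bZ))$ whose composite with the map of Proposition~\ref{prop:null} is the diagonal.
\end{prop}

\begin{proof}
For $\Sigma\in\bA_q$, an integer $r\ge0$ and $n\ge r$, define a complex over $Z_{n,m}$ by
\[
\mathsf T_r\Sigma=\bigoplus_{\sigma\in\Sigma}C_*\big(\cP_{n,m}(B(|\sigma|,r))\big),
\]
using oriented simplicial chains. The basis element $(\sigma,\tau)$ has the position and labels of $\sigma$, and is located at the barycentre of the simplex $\tau$. For fixed $n$ and $m$, the number of simplices in a summand is bounded. The complex has size at most $1$. So $\mathsf T_r\Sigma$ is an object of $\cV(\bZ)_q$.

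A morphism $f\colon\Sigma\to\Sigma'$ of propagation at most $r'-r$ induces the chain map $\mathsf T_r\Sigma\to \mathsf T_{r'}\Sigma'$ whose entry from $(\sigma,\tau)$ to $(\sigma',\tau)$ is $f_{\sigma'\sigma}$. Its blocks arise from blocks of $f$ by deleting entries, so they lie in $A$. Its $Z_{n,m}$-propagation is zero.

We claim that the inclusion $\mathsf T_0\Sigma\to \mathsf T_r\Sigma$ is a homotopy equivalence in $\cV(\bZ)_q$. It is split in each degree, so it suffices to contract the quotient. Let $F=B(x,r)$. Take a simplicial approximation $\varphi$, on a subdivision of $\cP(F)\times[0,1]$, of the homotopy from Lemma~\ref{lem:homotopy}. Simplicial approximations respect subcomplexes, and an approximation of the identity is left inverse to subdivision on oriented chains. So, with the usual sign,
\[
\tau\longmapsto \varphi_*\operatorname{sd}(\tau\times[0,1])
\]
is a contraction of $C_*(\cP(F),\cP(\{x\}))$. Every simplex in this chain is a face of a simplex that meets the track of $\tau$. Hence the contraction has $Z_{n,m}$-propagation at most $4$.

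For fixed $n$ and $m$, the pair and the homotopy are determined by a ball of fixed radius in $\Gamma_n$, together with its centre $x$ and the subset $F$. These data have finitely many isomorphism types. We choose one approximation for each type. The contractions then form an integer matrix with bounded entries, which is a morphism in $\bA_q$. This proves the claim. Since the complexes $\cP(F)$ are contractible, the same finiteness shows that the augmentation $\mathsf T_r\Sigma\to\Sigma$ is a homotopy equivalence in $\Ch\bA_q$, for each $n\ge r$ and $m$.

It remains to remove the parameter $r$. Let $\mathbf R_q$ be the additive category generated by the pairs $(\Sigma,r)$, where the morphisms $(\Sigma,r)\to(\Sigma',r')$ are those of propagation at most $r'-r$. We have constructed a functor $\mathsf T\colon\Ch\mathbf R_q\to\cV(\bZ)_q$, natural in $q$. It inverts the maps $(\Sigma,r)\to(\Sigma,r+1)$ given by the identity of $\Sigma$. For every $r$ we have
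\[
\operatorname{Hom}_{\bA_q}(\Sigma,\Sigma')=\colim_{r'}\operatorname{Hom}_{\mathbf R_q}\big((\Sigma,r),(\Sigma',r')\big).
\]
So the Verdier quotient of $\Ch\mathbf R_q$ by the cones of these maps is $\Ch\bA_q$. By its universal property, $\mathsf T$ descends to an exact functor $\Ch\bA_q\to\cV(\bZ)_q$ of stable $\infty$-categories, naturally in $q$. The augmentation descends too, and it identifies the composite to $\rprod_n\rprod_m\Ch\bA_q$ with the diagonal. Now apply $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The diagonal $\Phi(\bA)\to\rprod_n\rprod_m\Phi(\bA)$ is injective on homotopy groups. By Propositions~\ref{prop:null} and~\ref{prop:transfer} it is also zero. Hence $\Phi(\bA)\simeq0$.
\end{proof}

Polynomial rings over $A$ are again translation rings. Since geometric realizations commute with each other, Theorem B also holds for $\KH$.

\begin{cor}\label{cor:uf}
Let $\C_u[X]$ be the ring of complex matrices with bounded entries and finite propagation. Then $K_j^{\alg}(\C_u[X])=0$ for $j<0$, and diagonal projections induce an isomorphism $H_0^{\mathrm{uf}}(X;\Z)\cong K_0^{\alg}(\C_u[X])$.
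\end{cor}

\begin{proof}
Here each $\bA_q$ with $q\ge0$ is a filtered union of categories Morita equivalent to rings $\ell^\infty(Y)$, where $Y$ is a bounded neighbourhood of the diagonal in $X^{q+1}$. The stalk of $\ell^\infty(Y)$ at an ultrafilter is a valuation ring, and valuation rings have no negative $K$-theory \cite{KM}. By compactness of $\beta Y$, the same is true of $\ell^\infty(Y)$. Its group $K_0$ is $\ell^\infty(Y,\Z)$. By Theorem B, $K(\C_u[X])$ is connective, and its $\pi_0$ is the cokernel of $d_0-d_1\colon K_0(\bA_1)\to K_0(\bA_0)$. This cokernel is $H_0^{\mathrm{uf}}(X;\Z)$ by definition \cite{BW}.
\end{proof}

\section{Algebraic assembly}\label{sec:assembly}

\subsection{Spaces of bounded geometry}

We first treat diagonal operators. For a countable set $Y$, put $C_Y=\ell^\infty(Y,\KK)$. Let $J_Y\subset C_Y$ be the ideal of families whose members all lie in the Schatten class $\cL^p$; their Schatten norms need not be bounded. Lemma~\ref{lem:stable} applies to $C_Y$, whose $K$-groups are $\prod_Y\Z$ in even degrees and zero in odd degrees.

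\begin{lem}\label{lem:diagonal}
The map $\KH_*(J_Y)\to \KH_*(C_Y)$ is an isomorphism, and $K_j^{\alg}(J_Y)\to \KH_j(J_Y)$ is an isomorphism for $j\le0$.
\end{lem}

\begin{proof}
We use the following results of Corti\~nas--Thom \cite[\S6]{CT}. For a complete locally convex algebra $E$, put $F_j(E)=\KH_j(E\,\widehat\otimes\,\cL^1)$. Then $F_*$ is $2$-periodic and invariant under smooth homotopies, and $F_j(E)=K_j^{\alg}(E\,\widehat\otimes\,\cL^1)$ for $j\le0$. By excision, $F_1(E)$ is then $K_0$ of the algebra of smooth based loops in $E\,\widehat\otimes\,\cL^1$.

The norm of $C_Y$ and the Schatten norms of the individual members make $J_Y$ a Fr\'echet algebra. The algebra $J_Y\widehat\otimes\,\cL^1$ is a dense ideal in the Banach algebra $C_Y\widehat\otimes\,\cL^1$, so it is closed under holomorphic functional calculus. Likewise, the smooth loops in either algebra are dense and holomorphically closed in the continuous loops in the larger one. The density theorem for $K_0$ gives $F_*(J_Y)\cong F_*(C_Y)$.

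For $E=J_Y$ or $C_Y$, a unitary $H\otimes H\cong H$ gives a homomorphism $E\,\widehat\otimes\,\cL^1\to E$. Its composite with the corner embedding is conjugation by an isometry. This induces the identity on $\KH_*$, and on $K_j^{\alg}$ for $j\le0$. Both maps in the statement are therefore retracts of isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let all algebras act on $\ell^2(X,H)$, and let $I$ be $\C[M]$ or $\cB^pM$. The ring $A=\cA M$ is a translation ring with entries in $\mathbb B(H)$. The ideal $I$ is defined by a condition on each entry, so $A/I$ is a translation ring as well. Write $\mathbf I_q\subset\bA_q$ for the corresponding ideals. Theorem B, applied to $A$ and to $A/I$, gives
\begin{equation}\label{eq:relative}
|K(\bA_\bullet,\mathbf I_\bullet)|\simeq K(A,I),\qquad|\KH(\mathbf I_\bullet)|\simeq \KH(I).
\end{equation}
For $q\ge0$, consider the subcategory of $\bA_q$ in which labels are within distance $R$ of positions. It is Morita equivalent to $\ell^\infty(Y,\mathbb B(H))$, where $Y\subset X^{q+1}$ is the set of tuples of labels that can occur. The ideal corresponds to $C_Y$ or to $J_Y$.

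\smallskip\noindent(i) Take $I=\C[M]$. The complex $N^R$ is covered by the simplices spanned by the balls $B(x,R)$. Let $N^R_\bullet\to N^R$ be the \v Cech nerve of this cover. Thus $N_q^R$ is the disjoint union of the simplices spanned by the sets $B(x_0,R)\cap\dots\cap B(x_q,R)$. We place these simplices at infinite distance from each other. Naturality gives a commutative square
\[
\begin{tikzcd}[column sep=2cm]
{|K^{\lf}(N^R_\bullet)|}\ar[r,"\mu^{\alg}"]\ar[d]&{|K^{\mathrm{fp}}(N^R_\bullet)|}\ar[d]\\
K^{\lf}(N^R)\ar[r,"\mu^{\alg}"']&K^{\mathrm{fp}}(N^R).
\end{tikzcd}
\]

The top map is an equivalence in each simplicial degree. Indeed, $\C[N_q^R]$ is the $C^*$-algebra $C_Y$, where $Y$ is the set of components of $N_q^R$. By Lemma~\ref{lem:stable} the map is the usual assembly map, which here is the identity of $\prod_YK^{\tp}_*(\C)$.

For the left map, filter all complexes by their skeleta. The filtration is finite by bounded geometry. For a simplex $\tau$ of $N^R$, let $Y_\tau$ be the non-empty finite set of those $x$ with $\tau\subset B(x,R)$. On homotopy groups, the $s$-th layer is the product, over all $s$-simplices $\tau$, of the augmented chain complexes of the simplicial sets $Y_\tau^{\bullet+1}$ with coefficients in $K^{\tp}_{*-s}(\C)$. These complexes are acyclic, so the left map is an equivalence.

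Finally, let $\Sigma\in\bA_q$ have labels within distance $R$ of positions. Then $\ell^2(\Sigma,H)$ is an object of $\mathbf F(N^R_q)$, supported on the vertices. This defines a fully faithful functor, which respects the ideals and is natural in $q$ and $R$. Every object of $\mathbf F(N_q^R)$ is a summand of one in its image. So, in the colimit over $R$, the right map becomes the first equivalence in \eqref{eq:relative}. Hence the colimit of the bottom maps is an equivalence.

\smallskip\noindent(ii) By \eqref{eq:relative} it suffices to check both maps in each simplicial degree $q\ge0$. There they are isomorphisms by Lemmas~\ref{lem:stable} and~\ref{lem:diagonal}, together with excision for $C^*$-algebras \cite{SW}. The statement about $\mu$ follows from \eqref{eq:factor}.

\smallskip\noindent(iii) Take $I=\cB^pM$, and let $F_q$ be the fibre of $K(\bA_q,\mathbf I_q)\to \KH(\mathbf I_q)$. Let $q\ge0$. By Lemma~\ref{lem:diagonal}, this map is an isomorphism in degrees $\le0$, and $\KH_1(\mathbf I_q)=0$. So $\pi_jF_q=0$ for $j\le0$, and hence $\pi_j|F_\bullet|=0$ for $j\le0$. By \eqref{eq:relative}, the map $\pi_jK(A,I)\to \KH_j(I)$ is bijective for $j\le0$ and onto for $j=1$.

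For injectivity in degree one it suffices that $d_0-d_1\colon\pi_1F_1\to\pi_1F_0$ is onto. If $M$ is connected and non-compact, then $\Gamma_n$ is connected and infinite for some $n$. Exhaust it by finite sets $\emptyset=X_0\subset X_1\subset\cdots$ whose complements have no finite components. For $x\in X_i\setminus X_{i-1}$, let $s(x)$ be the next vertex on a shortest path in $X\setminus X_{i-1}$ from $x$ to $X\setminus X_i$. The map $s$ has bounded displacement. For each $y$, there are only finitely many pairs $(k,x)$ with $s^k(x)=y$.

The category $\bA_0$ is equivalent to the category of $X$-indexed families of Hilbert spaces, each zero or isomorphic to $H$, and bounded families of operators. In this model the functor $\mathsf S=\bigoplus_{k\ge0}s_*^k$ is defined, because the sum at each point is finite. It preserves the ideal, and $\mathsf S\cong\mathrm{id}\oplus s_*\mathsf S$. So $s_*-1$ is onto on $\pi_1F_0$. This map is $d_0-d_1$ composed with the functor $\bA_0\to\bA_1$ that replaces the label $y$ by $(y,s(y))$. Hence $d_0-d_1$ is onto.
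\end{proof}

\subsection{A space without bounded geometry}

The counterexample rests on one observation. An operator that only moves along the edges of the lattice $\Z^n$ can carry the fundamental class of the $n$-torus. The Rips complexes, on the other hand, do not reach the centres of the unit cubes until their scale is $n/2$.

\begin{proof}[Proof of Theorem C]
Write $X_n=\Z^n/\Lambda_n$ with $\Lambda_n=(n\Z)^n$. We detect classes by lifting operators, as in \cite{WY}. An operator of propagation $r$ on $M$ preserves $\ell^2(X_n,H)$ for large $n$. For $n>2r$, its restriction lifts uniquely to a $\Lambda_n$-invariant operator of propagation $r$ on $\ell^2(\Z^n,H)$. Lifting is multiplicative for large $n$. It therefore induces a homomorphism
\[
K_0^{\alg}(\C[M])\longrightarrow\rprod_nK_0(C^*\Lambda_n)=\rprod_nK^0(\widehat\Lambda_n)\longrightarrow\rprod_n\Z .
\]
The last map takes the top Chern character number on the dual torus $\widehat\Lambda_n$. Call the composite $c$.

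We first show that $c\circ\mu^{\alg}=0$. Let $z$ be a class in $K_0^{\lf}(N^R)$, with components $z_n\in K_0(N^R(X_n))$ for large $n$. Its index is given by a fixed polynomial formula in an operator of finite propagation and its adjoint. So the index lifts to the $\Lambda_n$-equivariant index of $z_n$.

Let $f_n\colon N^R(X_n)\to\R^n/\Lambda_n$ be the map that is affine on simplices. It classifies the covering, so the equivariant index is the slant product of $(f_n)_*z_n$ with the Poincar\'e bundle \cite{Lus}. Its top Chern number is, up to sign, the degree $n$ component of $\operatorname{ch}((f_n)_*z_n)$. The image of $f_n$ lies within $\ell^1$-distance $R$ of the lattice. For $n>2R$ it therefore misses the point $(\frac12,\dots,\frac12)$, and this component vanishes.

It remains to find a class on which $c$ has infinite order. For real $t$, put $t^\pm=\max(\pm t,0)$. Define
\[
\phi\colon\mathbb T^n\times S^n\longrightarrow S^{2n}\subset\R\oplus\C^n,\qquad
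\phi(\zeta,v)=\big(v_0,\ v_1^+\zeta_1-v_1^-,\ \dots,\ v_n^+\zeta_n-v_n^-\big).
\]
This map is a homeomorphism over the set where no complex coordinate lies in $(-\infty,0]$. So it has degree $\pm1$.

The Bott projection $b$ on $S^{2n}$ is an affine function of the real coordinates. Hence $b\circ\phi$ is a projection in the group ring $M_{2^n}(C(S^n))[\Z^n]$, supported on zero, the standard generators and their inverses. Since $n$ is even, the fundamental $K$-homology class of $S^n$ is given by a pair of representations of $C(S^n)$ with compact differences. Applying them to $b\circ\phi$ gives projections $p_n^\pm\in\mathbb B(H)[\Z^n]$ with the same bound on their support and with $p_n^+-p_n^-\in\KK[\Z^n]$. The class $[p_n^+]-[p_n^-]\in K^0(\mathbb T^n)$ is the slant product of $\phi^*[b]$ with the fundamental class of $S^n$. Its top Chern number is $\pm1$.

Let $p_n^\pm$ act on $\ell^2(X_n,H)$, and let $P^\pm$ be the direct sums over $n$. These are projections of propagation at most $1$, and $P^+-P^-\in\C[M]$. They define a class $\xi\in K_0^{\alg}(\C[M])$. Its lift is the restriction of $[p_n^+]-[p_n^-]$ from $\Z^n$ to $\Lambda_n$. This restriction is the push-forward along the finite covering $\mathbb T^n\to\widehat\Lambda_n$, which preserves the top Chern number. So every component of $c(\xi)$ is $\pm1$, and no non-zero multiple of $\xi$ lies in the image of $\mu^{\alg}$.
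\end{proof}

\begin{thebibliography}{MPVX15}
\addcontentsline{toc}{section}{References}
\small

\bibitem[AS16]{AS} N.~Alon and J.~Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem[Bar03]{Bar} A.~Bartels, Squeezing and higher algebraic $K$-theory, \emph{$K$-Theory} 28 (2003).

\bibitem[BL12]{BL} A.~Bartels and W.~L\"uck, The Borel conjecture for hyperbolic and CAT(0)-groups, \emph{Ann. of Math.} 175 (2012).

\bibitem[BW92]{BW} J.~Block and S.~Weinberger, Aperiodic tilings, positive scalar curvature, and amenability of spaces, \emph{J. Amer. Math. Soc.} 5 (1992).

\bibitem[BGT13]{BGT} A.~Blumberg, D.~Gepner and G.~Tabuada, A universal characterization of higher algebraic $K$-theory, \emph{Geom. Topol.} 17 (2013).

\bibitem[Bun25]{Bun} U.~Bunke, Transgressions and Chern characters in coarse homotopy theory, arXiv:2512.16749.

\bibitem[BKW21]{BKW} U.~Bunke, D.~Kasprowski and C.~Winges, On the Farrell--Jones conjecture for localising invariants, arXiv:2111.02490.

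\bibitem[CP14]{CP} G.~Corti\~nas and N.~C.~Phillips, Algebraic $K$-theory and properly infinite $C^*$-algebras, arXiv:1402.3197.

\bibitem[CTa18]{CTa} G.~Corti\~nas and G.~Tartaglia, Compact operators and algebraic $K$-theory for groups which act properly and isometrically on Hilbert space, \emph{J. Reine Angew. Math.} 734 (2018).

\bibitem[CTh08]{CT} G.~Corti\~nas and A.~Thom, Comparison between algebraic and topological $K$-theory of locally convex algebras, \emph{Adv. Math.} 218 (2008).

\bibitem[EL25]{EL} A.~Engel and M.~Ludewig, Transgressing the algebraic coarse character map, arXiv:2507.10816.

\bibitem[HLS02]{HLS} N.~Higson, V.~Lafforgue and G.~Skandalis, Counterexamples to the Baum--Connes conjecture, \emph{Geom. Funct. Anal.} 12 (2002).

\bibitem[HR00]{HR} N.~Higson and J.~Roe, \emph{Analytic $K$-Homology}, Oxford University Press, 2000.

\bibitem[KM21]{KM} S.~Kelly and M.~Morrow, $K$-theory of valuation rings, \emph{Compos. Math.} 157 (2021).

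\bibitem[Lin99]{Lin} E.~Lindenstrauss, Mean dimension, small entropy factors and an embedding theorem, \emph{Publ. Math. IH\'ES} 89 (1999).

\bibitem[Lus72]{Lus} G.~Lusztig, Novikov's higher signature and families of elliptic operators, \emph{J. Differential Geom.} 7 (1972).

\bibitem[MPVX15]{MPVX} G.~Miller, R.~Peng, A.~Vladu and S.~C.~Xu, Improved parallel algorithms for spanners and hopsets, \emph{Proc. SPAA}, 2015.

\bibitem[OAI26a]{OAIa} OpenAI, A counterexample to the coarse Novikov conjecture, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[OAI26b]{OAIb} OpenAI, The Bass trace conjecture and the characteristic-zero Kaplansky idempotent conjecture, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[RTY14]{RTY} D.~Ramras, R.~Tessera and G.~Yu, Finite decomposition complexity and the integral Novikov conjecture for higher algebraic $K$-theory, \emph{J. Reine Angew. Math.} 694 (2014).

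\bibitem[Roe93]{Roe} J.~Roe, Coarse cohomology and index theory on complete Riemannian manifolds, \emph{Mem. Amer. Math. Soc.} 104 (1993).

\bibitem[Ros05]{Ros} J.~Rosenberg, Comparison between algebraic and topological $K$-theory for Banach algebras and $C^*$-algebras, in \emph{Handbook of $K$-Theory}, Springer, 2005.

\bibitem[SW92]{SW} A.~Suslin and M.~Wodzicki, Excision in algebraic $K$-theory, \emph{Ann. of Math.} 136 (1992).

\bibitem[Wei89]{Wei} C.~Weibel, Homotopy algebraic $K$-theory, \emph{Contemp. Math.} 83 (1989).

\bibitem[WY12]{WY} R.~Willett and G.~Yu, Higher index theory for certain expanders and Gromov monster groups, I, \emph{Adv. Math.} 229 (2012).

\bibitem[Yu17]{Yu} G.~Yu, The Novikov conjecture for algebraic $K$-theory of the group algebra over the ring of Schatten class operators, \emph{Adv. Math.} 307 (2017).

\end{thebibliography}

\end{document}
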